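\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{note}[thm]{Note}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\newcommand{\g}{\mathbf{g}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\eh}{\mathbf{eh}}
\newcommand{\Rp}{\mathbf{R}^+}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\Lie}{\mathcal{L}}

\title{A logarithmic obstruction to the desingularization of compact Einstein orbifolds}
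\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find an obstruction to the desingularization of compact Einstein $4$-orbifolds by Eguchi-Hanson metrics which needs no assumption of integrability, rigidity, stability or nondegeneracy. It is the coefficient of $t^5\log t$ in the Einstein-Hilbert functional of the glued metrics, $t$ being the scale of the bubble. For a Ricci-flat limit, it forces the selfdual curvature to vanish at the singular points carrying the largest bubbles. This proves a conjecture of Ozuch when there is one singular point, or when the bubbles have comparable scales. For any Einstein constant and one singular point, the selfdual curvature at that point is of Kähler type or of Taub-Bolt type, and only the first is possible if the orbifold has integrable deformations.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

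A Riemannian metric $\g$ is Einstein when
$$\Ric(\g)=\Lambda\g$$
for a constant $\Lambda$. In dimension $4$, a sequence of compact Einstein manifolds with unit volume, bounded diameter and bounded Einstein constants subconverges to an Einstein orbifold, and Ricci-flat ALE spaces bubble out at the singular points \cite{and,bkn}. To describe the boundary of the moduli space of Einstein metrics, one has to know which orbifolds arise in this way. We study this question for the simplest singularity.

Throughout, $(M_o,\g_o)$ is a compact connected $4$-orbifold of unit volume with $\Ric(\g_o)=\Lambda_o\g_o$. Its singular points $p_1,\dots,p_m$, $m\geqslant1$, are modeled on $\RR^4/\ZZ_2$. A \emph{desingularization} is a sequence $(M,\g_n)$ of closed Einstein $4$-manifolds of unit volume, with Einstein constants $\Lambda_n\to\Lambda_o$, which converges to $(M_o,\g_o)$ in the Gromov-Hausdorff sense while an Eguchi-Hanson metric bubbles out at each $p_j$. We denote by $t_{n,j}$ the scale of this bubble, which is comparable to the inverse of the largest curvature of $\g_n$ near $p_j$, and we set
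$$\tau_n=\max_j t_{n,j}.$$
After passing to a subsequence, we orient a neighborhood of each $p_j$ so that its bubble has $W^+=0$. We write $\Rp=W^++\Scal/12$ for the selfdual block of the curvature operator. By a recent theorem of Yan \cite{yan}, the Eguchi-Hanson metric is the only Ricci-flat ALE manifold asymptotic to $\RR^4/\ZZ_2$, so the assumption on the bubbles is no restriction.

\subsection*{The second obstruction in the compact case}

Biquard \cite{biq1} found the obstruction $\det\Rp_{\g_o}(p_j)=0$, and Ozuch \cite{ozu1,ozu2} proved it under Gromov-Hausdorff convergence. The eigenvalues of $\Rp_{\g_o}(p_j)$ are therefore
$$(0,a_j,b_j),\qquad a_j+b_j=\Lambda_o.$$
In the asymptotically hyperbolic setting, desingularizations with $a_jb_j\neq0$ exist \cite{biq1}, and the product $a_jb_j$ governs the next term of the gluing \cite{biq2}.

The main theorem of Ozuch's article \cite{ozu3} states that in the compact case $a_jb_j=0$, as for a Kähler-Einstein metric. It assumes that $\g_o$ has integrable Einstein deformations and, in addition, one of the following:
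\begin{itemize}
\item the $\g_n$ are stable and Ricci-flat;
\item $M_o$ has one singular point and $\g_o$ is rigid.
\end{itemize}
Variants are proven there for \emph{transverse} or \emph{nondegenerate} sequences. These conditions require comparable scales, and bound the deformation of the orbifold in terms of these scales. Section 2 of \cite{ozu3} ends with the conjecture that for Ricci-flat metrics no extra assumption is needed: one should always have $\Rp_{\g_o}(p_j)=0$.

Later work has excluded spherical and hyperbolic orbifolds \cite{ozu4}, and has treated the limits which are Hermitian with $\Lambda_o>0$ \cite{lo}. To our knowledge, the second obstruction has not been obtained for a general limit without the above assumptions.

\subsection*{Ricci-flat orbifolds}

Our first result makes no assumption on the deformations of $\g_o$, nor on the speed at which they are approached.

\begin{thm}\label{thm RF}
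Assume that $\Lambda_o=0$, and let $(M,\g_n)$ be any desingularization of $(M_o,\g_o)$. Then $\Rp_{\g_o}(p_j)=0$ at every singular point such that
\begin{equation}\label{scales}
\liminf_{n\to\infty}\frac{\log t_{n,j}}{\log\tau_n}<\frac65 .
\end{equation}
In particular, the selfdual curvature vanishes at one singular point at least. It vanishes at all of them if $m=1$, or if the scales are comparable.

If the $\g_n$ are stable and Ricci-flat, then $\Rp_{\g_o}(p_j)=0$ for all $j$, whatever the scales.
\end{thm}

Thus a compact Ricci-flat orbifold with singularities $\RR^4/\ZZ_2$ cannot be desingularized if $W^+$ and $W^-$ are both nonzero at each singular point.

\subsection*{Arbitrary Einstein constants}

\begin{thm}\label{thm one}
Assume that $M_o$ has a single singular point $p$ and admits a desingularization. Then, in some orthonormal basis,
$$\Rp_{\g_o}(p)=\begin{bmatrix}0&0&0\\0&0&0\\0&0&\Lambda_o\end{bmatrix}\qquad\text{or}\qquad
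\Rp_{\g_o}(p)=\begin{bmatrix}0&0&0\\0&\Lambda_o/2&0\\0&0&\Lambda_o/2\end{bmatrix}.$$
If $\g_o$ has integrable Einstein deformations, the first alternative holds.
\end{thm}

The second matrix is the curvature of the orbifold limit of the AdS Taub-Bolt metrics, see \cite{ozu3}. In both cases $W^+(p)$ has a repeated eigenvalue. Theorems \ref{thm RF} and \ref{thm one} contain the main theorem of \cite{ozu3}: integrability is removed from its first case, and rigidity from its second. With several singular points, we obtain a balancing condition.

\begin{thm}\label{thm bal}
Let $(M,\g_n)$ be a desingularization for which each ratio $t_{n,j}/\tau_n$ converges, and let $J$ be the set of indices with a positive limit. Then the numbers
$$a_jb_j(a_j-b_j)^2,\qquad j\in J,$$
either all vanish or take both signs.
\end{thm}

\subsection*{A logarithmic obstruction}

The $\g_n$ are almost critical points of a function of finitely many variables: the scales $t_j$, and parameters $x$ which include the deformations of the orbifold. If these deformations are not integrable, the dependence on $x$ could compensate the obstruction $t_j^3a_jb_j$ of \cite{ozu3}. This dependence is however \emph{analytic}, so it cannot compensate a logarithm of $t_j$. We show that the first logarithmic term which survives at the critical points is a nonzero multiple of
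$$a_jb_j(a_j-b_j)^2\;t_j^5\log t_j .$$

The mechanism is modeled on the classical fact that a logarithm in the return map of a planar saddle loop prevents limit cycles from accumulating on it \cite{rou}. We exploit it by selecting a subanalytic curve along which the logarithms stay bounded. Path selection on degenerating Ricci-flat spaces also appears, for another purpose, in \cite{oai}. The gluing scheme and the use of the connection on $\Lambda^+$ come from \cite{biq1,biq2,ozu2}. The argument in the stable case follows \cite{biq3,ozu3}.

\subsection*{What remains open}

We do not prove the conjecture of \cite{ozu3} in full. For unstable metrics, it remains open at the singular points whose bubble is too small to satisfy \eqref{scales}. Our constraint is a single relation between all the bubbles, and we do not control the sign of the terms of size $\tau_n^6$ coming from the largest one. Nor do we decide whether the second alternative of Theorem \ref{thm one} occurs on a compact orbifold with $\Lambda_o\neq0$.

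\section{Main definitions}

\begin{note}
As in \cite{ozu3}, the main Einstein metrics are written in bold. We set $\Delta=-\nabla^*\nabla$. The weighted Hölder spaces are defined in Appendix \ref{app}.
\end{note}

\subsection{Einstein metrics and selfdual curvature}

Given $\Lambda$, let $G(g)=\Ric(g)-\frac12\Scal(g)g+\Lambda g$, and let $G'$ be its linearization. At an Einstein metric with constant $\Lambda$, set $B=\delta+\frac12d\tr$ and $P=\frac12\nabla^*\nabla-\mathring{R}$. The linearization of $\Ric-\Lambda$ is $P-\delta^*B$, and
\begin{equation}\label{bianchi}
2B\delta^*=\nabla^*\nabla-\Lambda,\qquad 2BP=(\nabla^*\nabla-\Lambda)B.
\end{equation}
Let $\Sigma^1=e^0\wedge e^1+e^2\wedge e^3$, $\Sigma^2$, $\Sigma^3$ be a standard frame of $\Lambda^+$, and let $(R_{ik})$ be the matrix of $\Rp$. A metric is Einstein if and only if the connection forms $A^i$ of $\Lambda^+$ satisfy, with cyclic permutations,
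\begin{equation}\label{structure}
d\Sigma^1=A^2\wedge\Sigma^3-A^3\wedge\Sigma^2,\qquad dA^1-A^2\wedge A^3=\sum_kR_{1k}\Sigma^k,\qquad \tr R=\Lambda .
\end{equation}
In this case $\delta W^+=0$ and, by \cite{der},
\begin{equation}\label{weitz}
\nabla^*\nabla W^+=6(W^+)^2-2\tr\big((W^+)^2\big)\,\mathrm{Id}-2\Lambda W^+ .
\end{equation}

\begin{defn}
A Ricci-flat metric is \emph{stable} if $P\geqslant0$. The metric $\g_o$ has \emph{integrable Einstein deformations} if, in a slice for the diffeomorphism group, the nearby metrics with Einstein constant $\Lambda_o$ form a manifold whose tangent space is the space of all infinitesimal Einstein deformations.
\end{defn}

\subsection{Eguchi-Hanson metrics}

Let $\sigma_i$ be the invariant $1$-forms on $\Sp^3$ with $d\sigma_1=\sigma_2\wedge\sigma_3$, cyclically. The Euclidean metric is $\e=dr^2+\frac{r^2}4\sum\sigma_i^2$, and the forms $d(r^2\sigma_i/4)$ are a parallel frame of $\Lambda^+$. We write $SU(2)$ for the subgroup of $SO(4)$ fixing the $\sigma_i$. The Eguchi-Hanson metric of scale $t$ on $T^*\Sp^2$ is
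$$\eh_t=\frac{r^2}{y}\Big(dr^2+\frac{r^2}{4}\sigma_1^2\Big)+\frac y4(\sigma_2^2+\sigma_3^2),\qquad y=\sqrt{r^4+t^2}.$$
It is the image of $t\,\eh$, where $\eh=\eh_1$, under $r\mapsto\sqrt t\,r$. Its bundle $\Lambda^+$ has a parallel frame $(\omega^i)$ asymptotic to the Euclidean one. On the zero section $\Sp^2=\{r=0\}$, the form $\omega^1$ restricts to the area form, and $\omega^2,\omega^3$ restrict to zero. For a function of $y$,
\begin{equation}\label{radial}
\Delta F=\frac4y\,\partial_y\big((y^2-t^2)\,\partial_yF\big).
\end{equation}

For a traceless symmetric endomorphism $q$ of $\Lambda^+\RR^4$, let
$$H(q)=\frac1{4r^2}\sum_{i,k}q_{ik}\sigma_i\sigma_k .$$
This tensor is harmonic, traceless, divergence-free and of size $r^{-4}$. We use the following classification, see \cite{bh}. A harmonic solution of the linearized Einstein equation on $\RR^4\setminus\{0\}$ which is homogeneous of order $-4$ is the sum of some $H(q)$, of the image of such a tensor under a reflection, and of a Lie derivative $\Lie_X\e$ with $X$ homogeneous of order $-3$. The second summand vanishes exactly when the linearized $W^+$ does. For instance,
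$$\eh=\e+H(q^0)+\Lie_X\e+O(r^{-8}),\qquad q^0=\diag(-\tfrac23,\tfrac13,\tfrac13).$$

\subsection{Naïve desingularizations}

Near each $p_j$, take harmonic coordinates on a ball $\{r<3r_0\}/\ZZ_2$ in which $\g_o=\e+O(r^2)$. The manifold $M$ is obtained by replacing this ball by $\{r<3r_0\}\subset T^*\Sp^2$. Let $\chi$ be a cut-off function equal to $1$ on $[0,1]$ and supported in $[0,2)$, and let $\eta_j=\chi(r/r_0)$ near $p_j$. For a tensor $h$ on $M_o$, let $h^\sharp$ be obtained by multiplying $h$ by $1-\chi(r/\sqrt{t_j})$ near each $p_j$. Fix a metric $\bar g_0$ on $M_o$ equal to $\e$ on the sets $\{r\leqslant2r_0\}$. For $t=(t_1,\dots,t_m)$, set $\tau=\max t_j$ and
$$\bar g_t=\bar g_0+\sum_j\eta_j(\eh_{t_j}-\e),\qquad g^D_t=\bar g_t+(\g_o-\bar g_0)^\sharp .$$
Let $r_D$ be equal to $(r^4+t_j^2)^{1/4}$ near the $j$-th bubble, and comparable to $1$ elsewhere. Likewise, let $\varpi$ be equal to $r_D+\sqrt{t_j}/r_D$ near the $j$-th bubble, and comparable to $1$ elsewhere. On $(T^*\Sp^2,\eh)$ we write $\rho=(1+r^4)^{1/4}$.

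Our starting point is \cite[Theorem 6.4]{ozu1}, also stated in \cite[Section 2]{ozu2}. For a desingularization, it gives $\beta\in(0,1)$ such that, after passing to a subsequence and acting by diffeomorphisms,
\begin{equation}\label{ozuch}
\|\g_n-g^D_{t_n}\|_{\varpi^\beta C^{4}}\longrightarrow0 .
\end{equation}
The gluing of \cite{ozu1} uses other cut-off functions, and rotations which converge along a subsequence. Absorbing the limit rotations in the charts, it differs from ours by $o(1)$ in this norm.

\subsection{Expansions at a singular point}\label{sec series}

A \emph{series} is a formal sum $k=\sum_{i\geqslant i_0}k_i$. Each $k_i$ is a polynomial in $\log r$ whose coefficients are $\ZZ_2$-invariant tensors on $\RR^4\setminus\{0\}$, homogeneous of \emph{order} $i$, meaning of size $r^i$. The orders are even for functions and $2$-tensors, and odd for vector fields and $1$-forms. A series is \emph{regular} if it is a Taylor series. We set
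$$N=\frac{\partial}{\partial\log r},$$
the derivative at fixed powers of $r$. It is a derivation which commutes with coordinate derivatives, and with regular changes of coordinates. For a scalar series in $r$ alone, $[\,\cdot\,]_0$ is the coefficient of $r^0(\log r)^0$.

The flat Laplacian is onto on series. A harmonic term $k_i$ contains no logarithm. It is a polynomial if $i\geqslant0$, it vanishes if $i=-1$, and it is a constant tensor divided by $r^2$ if $i=-2$. By induction on the order, a series of order $\geqslant-1$ solving a Laplace type equation with regular coefficients is regular.

We also use the formal solvability of the Einstein equation \cite{gas}: on $\RR^4$, every divergence-free symmetric $2$-tensor with homogeneous polynomial coefficients is the linearized Einstein tensor of a polynomial. By the Bianchi identity and induction on the order, this has two consequences. A regular metric $g$ can be made Einstein by a regular correction whose coefficients are bounded in terms of those of $G(g)$. At a regular Einstein metric, every regular divergence-free tensor is $G'(s)$ for a regular $s$.

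\section{Approximate Einstein metrics}

In this section we show that the $\g_n$ lie, up to $O(\tau_n^{20})$, in a finite-dimensional family of metrics which is analytic in all its parameters except the scales.

\subsection{Choice of a gauge}\label{sec gauge}

Let $V_t(g)=\tr_g(\nabla^g-\nabla^{\bar g_t})$, and let $V_o=V_0(\g_o)$, which vanishes near the singular points. Let $\Xi$ be the finite-dimensional space of vector fields, supported away from the singular points, given by Lemma \ref{lem right}. For $\xi\in\Xi$, consider the elliptic operator
$$\mathcal E(g)=\Ric(g)-\Lambda g-\tfrac12\Lie_{V_t(g)-V_o-\xi}\,g .$$
Its linearization on each bubble is $P_\eh$ at leading order. We denote by $L_o$ its linearization at $\g_o$, for $t=0$, $\Lambda=\Lambda_o$ and $\xi=0$.

The decaying kernel of $P_\eh$ has dimension $3$, and its elements are $O(r^{-4})$ \cite{biq1}. Let $\mathcal K$ be the kernel on $\rho^{3/2}C^{2,\alpha}$. Its elements are asymptotic to constants, so $\dim\mathcal K\leqslant13$. Every linear vector field is asymptotic to a unique harmonic vector field $Y$, and $\Lie_Y\eh\in\mathcal K$. The tensor $\mathbf o=\partial_t\eh_t|_{t=1}$ is traceless, and it is divergence-free because $r\partial_r=\frac12\nabla y$ is harmonic. Hence $\mathbf o\in\mathcal K$. It is not a Lie derivative, since it changes the area of the minimal surface $\Sp^2$. The isometry group has dimension $4$, so the $\Lie_Y\eh$ and $\mathbf o$ span a space of dimension $16-4+1=13$, which is $\mathcal K$.

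Fix a $3$-dimensional space $W_b$ of compactly supported tensors which pairs nondegenerately with the decaying kernel. It is a complement of the range of $P_\eh$, both on $\rho^{3/2}C^{2,\alpha}$ and on $\rho^{-1}C^{2,\alpha}$. For each quadratic tensor $H_2$ such that $P_\e H_2=\Lambda\e$ for some $\Lambda$, we can therefore choose, linearly in $H_2$, a solution of
\begin{equation}\label{h1}
P_\eh h_1-\Lambda\eh\in W_b,\qquad h_1=H_2+O(\rho^{-1}).
\end{equation}
These solutions form a finite-dimensional space $\mathcal V$ with $\mathcal V\cap\mathcal K=0$. Choose a linear map $\Pi$ to $\RR^{13}$, given by integration against compactly supported tensors, which is injective on $\mathcal K$ and vanishes on $\mathcal V$. For a tensor $h$ on $M$, let $\Pi_jh$ be the value of $\Pi$ on $t_j^{-1}h$, read in the rescaled coordinates of the $j$-th bubble.

Similarly, let $W_o$ be a complement of the range of $L_o$ on $r^{3/2}C^{2,\alpha}(M_o)$, and let $\Pi_o$ be a linear map which identifies its kernel with some $\RR^{d_o}$. We take both supported away from the singular points. Finally, $W_t$ is the sum of $W_o$ and of a copy of $W_b$ on each bubble.

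\begin{lem}\label{lem gauge}
After acting by diffeomorphisms and multiplying the $t_{n,j}$ by factors tending to $1$, we have $\|\g_n-g^D_{t_n}\|_{C^{2,\alpha}}\to0$ and
$$V_{t_n}(\g_n)=V_o+\xi_n\ \text{ with }\ \xi_n\in\Xi,\ \xi_n\to0,\qquad \Pi_j(\g_n-\eh_{t_{n,j}})=0\ \text{ for all }j .$$
\end{lem}

\begin{proof}
Let $Y_j$ be harmonic vector fields as above, transplanted to the bubbles, and let $t'_j=(1+s_j)t_{n,j}$. Assume that the $Y_j$ and $s_j$ have size at most $\epsilon$. We look for a map
$$\psi=\exp\Big(\sum_j\eta_jY_j+X\Big):(M,\g_n)\longrightarrow(M,\bar g_{t'}),\qquad X\in r_D\varpi^\beta C^{3,\alpha},$$
whose tension field is $-(V_o+\xi)\circ\psi$. This equation means that $V_{t'}(\psi_*\g_n)=V_o+\xi$.

In a neck, the Christoffel symbols of both metrics and the second derivatives of $\psi$ are $O(r_D^{-1}\varpi^\beta)$. The equation is thus given by a smooth map to $r_D^{-1}\varpi^\beta C^{1,\alpha}$, with bounds independent of $n$. By \eqref{ozuch}, its value at $(X,\xi)=0$ is $O(\epsilon)+o(1)$. Lemma \ref{lem right} and the contraction principle give a solution $(X,\xi)$ of size $O(\epsilon)+o(1)$, continuous in the $(Y_j,s_j)$.

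As $n\to\infty$, on the $j$-th bubble, $\psi$ subconverges to a harmonic map $\exp(Y_j+X_\infty)$ from $\eh$ to $\eh_{1+s_j}$, with $X_\infty$ of size $O(\epsilon)$ in $\rho^{1-\beta}C^{3,\alpha}$. The pair $(Y_j,s_j)$ solves the linearized equation, and $\nabla^*\nabla$ is invertible on this space. Hence $X_\infty=O(\epsilon^2)$, and
$$\Pi_j(\psi_*\g_n-\eh_{t'_j})=-\Pi(\Lie_{Y_j}\eh+s_j\mathbf o)+O(\epsilon^2)+o(1).$$
The linear term is onto $\RR^{13}$. For each small $\epsilon$ and all large $n$, Brouwer's theorem gives parameters for which these expressions vanish for every $j$. We conclude by letting $\epsilon$ tend to $0$ slowly.
\end{proof}

\subsection{Construction of the approximate metrics}

Our parameters are $x=(\kappa,\Lambda-\Lambda_o,\xi)$, with $\kappa\in\RR^{d_o}$. By the analytic implicit function theorem, for small $x$ there is a unique metric $g_x$ near $\g_o$ on $M_o$ such that, for $t=0$,
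$$\mathcal E(g_x)\in W_o,\qquad\Pi_o(g_x-\g_o)=\kappa,\qquad g_x(p_j)=\e .$$
It is smooth in the orbifold sense and analytic in $x$.

We call a function of several small positive variables \emph{polyhomogeneous} if it has a joint asymptotic expansion, which may be differentiated, in nonnegative integer powers of these variables and of their logarithms. We require that the logarithm of a variable only appear together with a positive power of that variable. Let $\A$ be the space of families of $2$-tensors on $M$, holomorphic in $x$ on a fixed small complex ball, which are polyhomogeneous
\begin{itemize}
\item in $t$, on compact subsets of $M_o\setminus\{p_j\}_j$;
\item in $t$, after division by $t_j$, on compact subsets of the $j$-th rescaled bubble;
\item in $u=r^2$, $v=t_j/r^2$ and $(t_i)_{i\neq j}$, in the Cartesian frame of the $j$-th neck.
\end{itemize}
The first two expansions are called \emph{outer} and \emph{inner}. They are power series in $t$ whose coefficients are polynomial in $\ell=(\ell_j)_j=(\log t_j)_j$, and we call \emph{degree} the total degree in $t$. Each coefficient has an expansion as a series at $p_j$, respectively at infinity. A neck monomial $t^Iu^kv^l$, with $I_j=0$, has
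\begin{equation}\label{degrees}
\text{outer degree }|I|+l,\qquad\text{inner degree }|I|+k,\qquad\text{order }2(k-l).
\end{equation}
Let $\A^{a,b}$ consist of the elements which vanish at $u=0$ in the necks and at $t_j=0$ on the $j$-th bubble, and whose outer and inner expansions start in degrees $\geqslant a$ and $\geqslant b$.

\begin{prop}\label{prop family}
There is a family of metrics $g_{x,t}\in\bar g_t+(g_x-\bar g_0)^\sharp+\A^{1,1}$ and there are $w_{x,t}\in W_t$ such that, uniformly in $x$,
$$\|\mathcal E(g_{x,t})-w_{x,t}\|_{r_D^{-1/2}C^\alpha}+|\Pi_o(g_{x,t}-\g_o)-\kappa|+\sum_jt_j^{-3/4}|\Pi_j(g_{x,t}-\eh_{t_j})|=O(\tau^{20}).$$
Write $g_x=\e+H_2+O(r^4)$ at $p_j$. Then:
\begin{enumerate}
\item the $j$-th inner expansion is $\eh+t_jh_1$ plus terms of degree $\geqslant2$ divisible by $t_j$, where $h_1\in\mathcal V$ is given by \eqref{h1};
\item the outer expansion is $g_x$ plus terms of degree $\geqslant2$;
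\item the outer terms of degrees $2$ and $3$ have order $\geqslant-4$ at $p_j$, and their part of order $-4$ is $t_j^2(\eh)_{-4}+t_j^3(h_1)_{-4}$.
\end{enumerate}
\end{prop}

\begin{proof}
Start from $g=\bar g_t+(g_x-\bar g_0)^\sharp$ and $w=\mathcal E(g_x)$. The error $E=r_D^2(\mathcal E(g)-w)$ lies in $\A^{1,1}$. We improve it alternately on the bubbles and on the orbifold. We correct the normalizations $\Pi_j$ and $\Pi_o$ in the same degrees.

Assume that $E\in\A^{a,a}$. Consider a term $t^I\ell^KE_{I,K}$ of degree $a$ of the $j$-th inner expansion. Then $I_j\geqslant1$, and $E_{I,K}$ has orders $\leqslant0$ at infinity by \eqref{degrees}. Solve $P_\eh h=-\rho^{-2}E_{I,K}$ modulo $W_b$ in $\rho^{3/2}C^{2,\alpha}$, with the value of $\Pi h$ which cancels the corresponding term of $\Pi_j(g-\eh_{t_j})$. The solution has an expansion with orders $\leqslant0$. Hence $\eta_jt^I\ell^Kh$, transplanted to $M$ as a perturbation of $t_j^{-1}g$, lies in $\A^{a,a}$. The inner term of degree $0$ of $g$ is $\eh$. So after adding these corrections and updating $w$, we have $E\in\A^{a,a+1}$.

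Now the outer terms $t^I\ell^KE_{I,K}$ of degree $a$ have orders $\geqslant2$ at every $p_j$. Let $L_x$ be the linearization of $\mathcal E$ at $g_x$. For small $x$, we can solve $L_xh=-r^{-2}E_{I,K}$ modulo $W_o$ in $r^{3/2}C^{2,\alpha}$, with prescribed $\Pi_oh$ and holomorphically in $x$. The solution has orders $\geqslant2$, so $t^I\ell^Kh^\sharp\in\A^{a,a+1}$. Adding these corrections gives $E\in\A^{a+1,a+1}$.

We stop at $a=25$. A monomial of $\A^{25,25}$ is at most $u\tau^{24}$ before logarithms. It is therefore $O(u^{3/4}\tau^{20})$ with them, whatever the ratios of the $t_j$. This gives the estimate.

The inner coefficient of $t_j$ solves the equation in \eqref{h1}, equals $H_2+O(\rho^{3/2})$, and is killed by $\Pi$. It is therefore the element $h_1$ of $\mathcal V$, which proves (1). The tensor $h_1$ has no term of order $0$, and $\eh$ has only the orders $0,-4,-8,\dots$. By \eqref{degrees}, the outer coefficients of degree $1$ then have orders $\geqslant2$. They solve $L_xh\in W_o$ and $\Pi_oh=0$, so they vanish. This proves (2), and (3) follows from (1) and \eqref{degrees}.
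\end{proof}

\subsection{Control of the Einstein metrics}

Let $x_n=(\Pi_o(\g_n-\g_o),\Lambda_n-\Lambda_o,\xi_n)$, which tends to $0$. With these parameters, $\mathcal E(\g_n)=0$. The difference $\mathcal E(\g_n)-\mathcal E(g_{x_n,t_n})$ is a linear operator applied to $\g_n-g_{x_n,t_n}$. Both metrics are $o(1)$-close to $g^D_{t_n}$ in $C^{2,\alpha}$, so this operator is $o(1)$-close to that of Lemma \ref{lem est}. That lemma, Lemma \ref{lem gauge} and Proposition \ref{prop family} give
\begin{equation}\label{close}
\|\g_n-g_{x_n,t_n}\|_{r_D^{3/2}C^{2,\alpha}}=O(\tau_n^{20}).
\end{equation}

\begin{note}
From now on, expansions are evaluated at $(x_n,t_n,\log t_n)$ and we often drop the index $n$. We write $O^*(\tau^d)$ for a quantity which is $O(\tau^{d-\epsilon})$ for every $\epsilon>0$. For a series, this is meant coefficientwise. For a tensor with an expansion, it is meant for the derivatives on compact sets, the coefficients and the remainders.
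\end{note}

\begin{lem}\label{lem small}
Let $d\leqslant7$. The sum of the terms of degree $<d$ of the outer expansion of $G(g_{x,t})$, or of an inner expansion, is $O^*(\tau^d)$. For the $j$-th inner expansion, it is $O^*(t_j\tau^{d-1})$ if $t_j\geqslant\tau^2$.
\end{lem}

\begin{proof}
Let $T$ be the outer sum. All its derivatives, coefficients and remainders are bounded independently of $n$. By \eqref{close}, $|T|\leqslant O^*(\tau^d)r^{-C}$ for $r\geqslant\tau^{1/4}$, with $C$ fixed.

Consider the annulus $\tau^\epsilon\leqslant r\leqslant2\tau^\epsilon$, and expand $T$ to an order so high that the remainder is $O(\tau^{d+1})$ there. The finitely many functions $r^i\log^cr$ are linearly independent. Hence the coefficients of order $i$ are $O(\tau^{d-C_i\epsilon})$, with $C_i$ independent of $\epsilon$. The bounds on the remainders follow by treating $r\geqslant\tau^\epsilon$ and $r\leqslant\tau^\epsilon$ separately. Those on the derivatives follow by interpolation.

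The inner case is identical, using $\rho\leqslant\tau^{-1/4}$ and the divisibility by $t_j$.
\end{proof}

In particular $G(g_x)=O^*(\tau^2)$. By Section \ref{sec series}, at each $p_j$ there is a regular Einstein metric $\gamma_j$, with constant $\Lambda_n$, such that
$$\gamma_j(0)=\e,\qquad\gamma_j-g_x=O^*(\tau^2).$$
Its curvature at the origin tends to that of $\g_o$ at $p_j$. Let $k_j$ be the series at $p_j$ of the outer expansion of $g_{x,t}$ truncated after degree $3$, minus $\gamma_j$. Then
\begin{equation}\label{kj}
k_j=O^*(\tau^2),\qquad G'_{\gamma_j}(k_j)=O^*(\tau^4).
\end{equation}

\section{Logarithmic terms of the Einstein-Hilbert functional}

\subsection{Expansion of the functional}\label{sec exp}

For the metric $g_{x,t}$, set
$$\Phi(x,t)=2\Lambda+\int_M(\Scal-2\Lambda)\,dv .$$
The integrand is $r_D^{-2}dv$ times a polyhomogeneous function. By the singular asymptotics lemma \cite{bs,mel}, $\Phi$ is polyhomogeneous in $t$ with coefficients analytic in $x$, and its expansion is obtained as follows. Cut each neck along a sphere of radius $r$. Integrate the outer expansion term by term outside the spheres, and the inner expansions inside. Expand the results as series in $r$, the radial variable of the $j$-th bubble being $r/\sqrt{t_j}$, and apply $[\,\cdot\,]_0$. We call this the \emph{finite part} of the integral.

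Let $f(x,t,\ell)$ be the sum of the terms of degree $\leqslant20$. It is analytic in $x$ and polynomial in $(t,\ell)$, and $\ell_j$ only appears in monomials divisible by $t_j$.

The differential of $\Phi$ is $-\int\langle G(g),dg\rangle\,dv+2(1-\mathrm{Vol})\,d\Lambda$, and the tensors $\partial_xg_{x,t}$ and $t_j\partial_{t_j}g_{x,t}$ are bounded. By \eqref{close}, along our sequence,
\begin{equation}\label{critical}
|\partial_xf|+\sum_j|(t_j\partial_{t_j}+\partial_{\ell_j})f|\leqslant C\tau^{20},\qquad f=4\Lambda_n+O(\tau^{20}).
\end{equation}

\subsection{A global constraint}

The next proposition uses only \eqref{critical} and the form of $f$. We write $(\cdot)_\pm$ for the positive and negative parts.

\begin{prop}\label{prop freeze}
Along the sequence, $f-4\Lambda_o=O(\tau^{19})$. For large $n$ and both choices of signs,
$$\sum_j(\partial_{\ell_j}f)_\pm\leqslant50\sum_j(\partial_{\ell_j}f)_\mp+\tau^{10}.$$
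\end{prop}

\begin{proof}
We argue by contradiction, along a subsequence. We may assume that each index satisfies either $t_j\geqslant\tau^{21}$ for all $n$, or $t_j<\tau^{21}$ for all $n$. Setting $t_j=0$ for the latter indices changes $f$, and the derivatives under consideration, by $O(\tau^{20})$. So we assume that $t_j\geqslant\tau^{21}$ for all $j$. We use the facts on definable sets collected in \cite{dm}.

Suppose that the first claim fails. Consider the set of $(x,t)$, with $x$ in a small closed ball and $\ell=\log t$, on which $0<\tau^{21}\leqslant t_j$, the inequality of \eqref{critical} holds, and $|f-4\Lambda_o|>\tau^{19}$. It is definable in the o-minimal structure $\RR_{\mathrm{an},\exp}$, and the origin is in its closure. It therefore contains a $C^1$ curve which tends to the origin and has monotone coordinates. Along this curve $f\to4\Lambda_o$, and
$$|df|\leqslant C\tau^{20}\Big(|dx|+\sum_j|d\log t_j|\Big)\leqslant C'\tau^{39/2}\Big(|dx|+\sum_j\big|d\big(t_j^{1/42}\big)\big|\Big).$$
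Integrating from the origin gives $f-4\Lambda_o=o(\tau^{19})$, a contradiction.

Suppose that the second claim fails, say for the upper signs. We now treat $\ell$ as an \emph{independent} variable. Let $Z$ be the set of $(x,t,\ell)$, with $x$ in a small closed ball, on which $0<\tau^{21}\leqslant t_j$, the inequality of \eqref{critical} holds, and
$$|f-4\Lambda_o|\leqslant C\tau^{19},\qquad\sum_j(\partial_{\ell_j}f)_+\geqslant50\sum_j(\partial_{\ell_j}f)_-+\tfrac12\tau^{10}.$$
This set is globally subanalytic. It contains the points of our subsequence, for which $|\ell|\leqslant C|\log\tau|$. The function
$$\mu(R)=\inf\{\tau:(x,t,\ell)\in Z,\ |\ell|\leqslant R\}$$
is globally subanalytic. If it were always positive, it would be bounded below by a negative power of $R$ for large $R$. This is incompatible with $\mu(C|\log\tau_n|)\leqslant\tau_n$. Hence $\mu(R)=0$ for some $R$.

By curve selection, there is an analytic arc $s\mapsto(x,t,\ell)(s)$, $s\in[0,1)$, which lies in $Z$ for $s>0$ and has $\tau(0)=0$. Let $c_j$ and $c$ be the vanishing orders of $t_j$ and $\tau$, so that $0<c\leqslant c_j\leqslant21c$. Since $\ell$ is analytic at $s=0$, we have $s\,d\ell/ds\to0$. Therefore
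$$s\frac{df}{ds}=-\sum_j(c_j+o(1))\,\partial_{\ell_j}f+O(\tau^{20})\leqslant-\frac c4\tau^{10}+O(\tau^{20}).$$
But $f-4\Lambda_o$ is analytic in $s$ and is $O(\tau^{19})$, so $s\,df/ds=O(\tau^{19})$. This is a contradiction.
\end{proof}

\subsection{Localization at the singular points}

For a metric $g$ and a $2$-tensor $h$ on a neck, consider three functions of $r$. The first, $\vartheta_g(h)$, is the flux of $\operatorname{div}h-d\tr h$ through the sphere of radius $r$. The others are
$$\mathsf L(g)=r\partial_r\int^r(\Scal-2\Lambda)\,dv,\qquad\mathsf G_g(h)=r\partial_r\int^r\langle G(g),h\rangle\,dv .$$
Writing $D_h$ for the derivative with respect to $g$ in the direction $h$, we have
\begin{equation}\label{firstvar}
D_h\mathsf L=-\mathsf G_g(h)+r\partial_r\vartheta_g(h).
\end{equation}
The usual symplectic flux of the Einstein equation is $\Omega_g(h,k)=D_h\vartheta(k)-D_k\vartheta(h)$. At an Einstein metric, it is the flux of a current whose divergence is $\langle G'h,k\rangle-\langle h,G'k\rangle$. It is thus independent of $r$ for solutions of $G'=0$. Cutting off $X$ and using the Bianchi identity, one sees that $\Omega_g(\Lie_Xg,h)$ is a constant multiple of the flux of $G'(h)(X,\cdot)$. In particular it vanishes when $G'h=0$.

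\begin{prop}\label{prop local}
Along the sequence, $\partial_{\ell_j}f=\frac14\big[\Omega_{\gamma_j}(k_j,Nk_j)\big]_0+O^*(\tau^6)$.
\end{prop}

\begin{proof}
Terms of degree $\geqslant6$ are $O^*(\tau^6)$, so we work modulo degree $6$. Only finitely many coefficients of the series are then involved. Let $g$ be the expansion of $g_{x,t}$ in the $j$-th neck, and set
$$\mathcal H(g)=\big[\vartheta_g(Ng)-\mathsf L(g)\big]_0 .$$

Differentiate the finite part of Section \ref{sec exp} with respect to $\ell_j$. There are three contributions.
\begin{itemize}
\item The logarithm of the inner radial variable is $\log r-\ell_j/2$. This gives $-\frac12[\mathsf L(g)]_0$, since $[N\,\cdot\,]_0=[r\partial_r\,\cdot\,]_0$.
\item The dependence of the coefficients on $\ell_j$ gives, by \eqref{firstvar}, the finite part of $-\int\langle G,\partial_{\ell_j}g\rangle\,dv$. It is $O^*(\tau^6)$ by Lemma \ref{lem small}.
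\item It also gives boundary terms. They cancel in the other necks. In the $j$-th neck, the inner derivative $\partial_{\ell_j}g$ exceeds the outer one by $\frac12Ng$, which leaves $\frac12[\vartheta_g(Ng)]_0$.
\end{itemize}
Hence $\partial_{\ell_j}f=\frac12\mathcal H(g)+O^*(\tau^6)$.

Since $N$ is a derivation, $N(\vartheta_g(h))=D_{Ng}\vartheta(h)+\vartheta_g(Nh)$. Together with \eqref{firstvar}, this gives the identity
$$D_h\mathcal H=\big[\Omega_g(h,Ng)+\mathsf G_g(h)\big]_0 .$$
Write $g=\gamma_j+K$, where $K=k_j+O^*(\tau^4)$. As $\gamma_j$ is regular, $N\gamma_j=0$ and $\mathcal H(\gamma_j)=0$. By \eqref{kj}, $G(\gamma_j+sK)=O^*(\tau^4)$ for $s\in[0,1]$. Thus
$$\frac d{ds}\mathcal H(\gamma_j+sK)=s\big[\Omega_{\gamma_j}(k_j,Nk_j)\big]_0+O^*(\tau^6),$$
and we integrate in $s$.
\end{proof}

\section{Explicit value of the obstruction}

\subsection{An invariant of Einstein metrics at a point}

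Let $\gamma$ be a regular Einstein metric in normal coordinates. For $q$ as in Section 1.2, we construct a series $k^q=H(q)+\cdots$ with $P_\gamma k^q=0$, order by order.

The term of order $-2$ is determined up to $K/r^2$, with $K$ constant. By \eqref{bianchi}, the term $(Bk^q)_{-3}$ is harmonic, so it equals $r^{-4}T(r\partial_r,\cdot)$ for a constant matrix $T$. Adding $K/r^2$ changes $T$ by $2K-(\tr K)\e$. We fix $K$ by requiring $T$ to be antisymmetric. In each order $i\geqslant0$, we require the part of $k^q_i$ without logarithm to be orthogonal, on the unit sphere, to the harmonic polynomials of degree $i$. Set
$$\PP(q)=\big[\Omega_\gamma(k^q,Nk^q)\big]_0 .$$
By construction, $\PP$ is $SO(4)$-invariant and quadratic in $q$. It is a polynomial of weight $6$ in the Taylor coefficients of $\gamma$, a coefficient of order $i$ having weight $i$.

\begin{lem}\label{lem P}
Let $k$ be a series of order $\geqslant-4$ with $G'_\gamma(k)=0$ and $k_{-4}=H(q)+\Lie_X\e$, where $X$ is homogeneous of order $-3$.
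\begin{enumerate}
\item We have $[\Omega_\gamma(k,Nk)]_0=\PP(q)$.
\item Up to a Lie derivative, $Nk$ is a regular solution $s$ with $s(0)=0$. For any such $s$, we have $\PP(q)=c_0\langle q,W^+(s_2)\rangle$, where $W^+(s_2)$ is the linearized curvature of $s_2$ and $c_0\neq0$ is universal.
\item If $\gamma$ stays bounded, $k=O^*(\tau^2)$, and the assumptions hold up to $O^*(\tau^4)$, then \textup{(1)} holds up to $O^*(\tau^6)$.
\end{enumerate}
These statements hold in any regular coordinates with $\gamma(0)=\e$.
\end{lem}

\begin{proof}
Neither a regular change of coordinates nor the addition of a Lie derivative to $k$ changes the constant flux $\Omega(k,Nk)$. Subtract $\Lie_X\gamma$, so that $k_{-4}=H(q)$ and $Bk$ has order $\geqslant-3$. By \eqref{bianchi}, we can solve $B\Lie_Y\gamma=Bk$ with $Y$ of order $\geqslant-1$. After subtracting $\Lie_Y\gamma$, we have $Bk=0$ and $Pk=0$.

The series $k-k^q$ is in the kernel of $P$ and has order $\geqslant-2$, so its term of order $-2$ is some $K/r^2$. The condition $Bk=0$ gives $T+2K-(\tr K)\e=0$. As $T$ is antisymmetric, $K=0$, and $k-k^q$ is regular. In the same way $Nk$, which has order $\geqslant-2$ and is killed by $P$ and $B$, is regular. The flux $\Omega$ of two regular series has order $\geqslant2$. This proves (1).

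Subtracting the Lie derivative along a linear vector field, we replace $Nk$ by $s$ with $s(0)=0$. Then $[\Omega_\gamma(k,s)]_0=\Omega_\e(H(q),s_2)$. This bilinear form is invariant and vanishes on Lie derivatives, so it is a multiple of $\langle q,W^+(s_2)\rangle$. For $s_2=r^6H(q)$, both tensors are tangent to the spheres, traceless and divergence-free. In this case $\Omega_\e$ is a nonzero multiple of the boundary term in Green's formula for the Laplacian, which is $6\int_{\Sp^3}|H(q)|^2$. This proves (2).

The proof of (1) consists of finitely many linear steps with bounded coefficients. Under the assumptions of (3), each holds up to $O^*(\tau^4)$, and the errors are paired with series of size $O^*(\tau^2)$.
\end{proof}

\subsection{Diagonal Einstein metrics}

Consider the metrics
$$g=w_1w_2w_3\,ds^2+\frac{w_2w_3}{w_1}\sigma_1^2+\frac{w_3w_1}{w_2}\sigma_2^2+\frac{w_1w_2}{w_3}\sigma_3^2,$$
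where the $w_i$ are functions of $s$. We have $\Sigma^1=w_2w_3\,ds\wedge\sigma_1+w_1\sigma_2\wedge\sigma_3$, $A^i=A_i\sigma_i$ and $\Rp=\diag(R_1,R_2,R_3)$. The system \eqref{structure} becomes, with cyclic permutations,
\begin{equation}\label{ode}
\begin{gathered}
w_1'=w_2w_3-w_1(w_2A_2+w_3A_3),\qquad A_1'=w_2w_3R_1,\\
w_1R_1=A_1-A_2A_3,\qquad R_1+R_2+R_3=\Lambda .
\end{gathered}
\end{equation}
Take a solution with $w_2=w_3=w$ and $A_2=A_3=A$. Vary $(w_2,w_3)$ by $(\phi,-\phi)$ and $(A_2,A_3)$ by $(\psi,-\psi)$. The metric varies by
\begin{equation}\label{odd}
\frac{2\phi}{w}\,w_1(\sigma_3^2-\sigma_2^2),
\end{equation}
the eigenvalue $R_2$ varies by $((1+A_1)\psi-R_2\phi)/w$, and the linearized equations are
\begin{equation}\label{lin}
\phi'=-w_1(1+A_1)\phi+w^2\psi,\qquad\psi'=w_1\big((1+A_1)\psi-2R_2\phi\big).
\end{equation}

\begin{prop}\label{prop P}
There is a universal constant $c_1\neq0$ with the following property. If $\Rp_\gamma(0)=\diag(R_1,R_2,R_3)$ and $q=\diag(q_1,q_2,q_3)$, then
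\begin{equation}\label{formula}
\PP(q)=c_1\Big(\sum_{\mathrm{cyclic}}q_1(R_2-R_3)\Big)\Big(\sum_{\mathrm{cyclic}}q_1R_1(R_2-R_3)\Big).
\end{equation}
Moreover $\PP$ depends on $\gamma$ only through $\Rp_\gamma(0)$, as a cubic polynomial.
\end{prop}

\begin{proof}
\emph{Step 1: invariance.} The Taylor coefficients of $\gamma$ are polynomials in $\Lambda$ and in the totally symmetric spinor parts of the $\nabla^iW^\pm(0)$ \cite[Chapter 5]{pr}. Here $i$ is even, by $\ZZ_2$-invariance. Under $SU(2)$, the tensors $q$ and $\Rp$ have spin $0$, and $W^-$ has spin $2$. The symmetric parts of $\nabla^2W^+$, $\nabla^2W^-$, $\nabla^4W^+$, $\nabla^4W^-$ have spins $1,3,2,4$. So no invariant of weight $6$ contains a derivative, and
\begin{equation}\label{inv}
\PP=\PP^+(q,\Rp)+|W^-|^2\big(\nu_1\Lambda\tr q^2+\nu_2\tr(q^2W^+)\big)+\nu_3\det W^-\,\tr q^2,
\end{equation}
where $\PP^+$ is cubic in $\Rp$ and the $\nu_i$ are constants.

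\emph{Step 2: the polynomial $\PP^+$.} For constants $C$ and $\lambda$, the following formulas solve \eqref{ode} with $\Lambda=3C$, in a variable $z$ with $z'=w^2$. They describe the Taub-NUT-de Sitter metrics.
\begin{gather*}
w_1=z(1-z),\qquad w=(1-z)A,\qquad A^2=1-C(1-z^2)+\lambda\frac{1-2z}{(1-z)^2},\\
R_1=C+\frac{2\lambda}{(1-z)^3},\qquad R_2=R_3=C-\frac{\lambda}{(1-z)^3},\qquad A_1=1-(1-z)R_2 .
\end{gather*}
The metric is $\frac{w_1}{w^2}dz^2+\frac{w^2}{w_1}\sigma_1^2+w_1(\sigma_2^2+\sigma_3^2)$. When $C=1+\lambda$, we have $A^2=z^2(1+\lambda-\lambda(1-z)^{-2})$, and the metric is regular at the origin for $z=r^2/4$. There $\Rp=\diag(1+3\lambda,1,1)$, and $W^-=0$ by $SU(2)$-invariance. We take this metric as $\gamma$.

Differentiating in $\lambda$ at fixed $C$ gives a solution of $G'_\gamma(k)=0$ which is rational in $z$, so $Nk=0$. Its leading term is a nonzero multiple of $r^{-4}(\frac{r^2}4\sigma_1^2-dr^2)$, for which $q$ is a nonzero multiple of $q^0$. Hence $\PP(q^0)=0$.

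Next we solve \eqref{lin}. In the variable $z$, it gives
$$\phi_{zz}=(\mathsf m^2-\mathsf m_z-\mathsf n)\phi,\qquad\mathsf m=\frac{w_1(1+A_1)}{w^2},\qquad\mathsf n=\frac{2w_1R_2}{w^2}.$$
We have $w^2/(zw_1)=1-(1+2\lambda)z-\lambda z^2+O(z^3)$, and
$$1+A_1=1+(1+3\lambda)z+3\lambda z^2+O(z^3),\qquad R_2=1-3\lambda z-6\lambda z^2+O(z^3).$$
Therefore
\begin{align*}
z\mathsf m&=1+(2+5\lambda)z+(2+13\lambda+10\lambda^2)z^2+O(z^3),\\
z\mathsf n&=2+2(1-\lambda)z+2(1-4\lambda-2\lambda^2)z^2+O(z^3).
\end{align*}
The cubic term of $z\mathsf m$ cancels at the order we need. We find $\mathsf m^2-\mathsf m_z-\mathsf n=2z^{-2}+U_1z^{-1}+U_2+U_3z+O(z^2)$, with
$$U_1=2+10\lambda,\qquad U_2=4+35\lambda+35\lambda^2,\qquad U_3=6+80\lambda+174\lambda^2+100\lambda^3 .$$
The indicial roots are $-1$ and $2$. The method of Frobenius gives a solution
$$\phi=\frac1z-\frac{U_1}2+\Big(\frac{U_1^2}4-\frac{U_2}2\Big)z+\frac13\Big(\frac{U_1^3}{4}-U_1U_2+U_3\Big)z^2\log z+\cdots,$$
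and
$$\frac{U_1^3}{4}-U_1U_2+U_3=-96\lambda^2 .$$
Let $k$ be the corresponding variation \eqref{odd}, and let $q'=\diag(0,1,-1)$. Then $k_{-4}$ is a fixed nonzero multiple of $H(q')$. The series $Nk$ has order $\geqslant2$, and $(Nk)_2$ is a fixed nonzero multiple of $\lambda^2r^6H(q')$. By Lemma \ref{lem P} and its proof, $\PP(q')$ is a fixed nonzero multiple of $\lambda^2$.

There is no cross term between $q^0$ and $q'$, by the symmetry exchanging the indices $2$ and $3$. By homogeneity, whenever $R_2=R_3$,
$$\PP^+=c_1R_2(R_1-R_2)^2(q_2-q_3)^2,\qquad c_1\neq0 .$$
This agrees with \eqref{formula}. Both $\PP^+$ and the right-hand side of \eqref{formula} are invariant under permutations of the indices. Their difference is thus $\prod_{i<k}(R_i-R_k)$ times a quadratic form in $q$ which is alternating under permutations. There is no such nonzero form on traceless diagonal matrices. So $\PP^+$ is given by \eqref{formula}.

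\emph{Step 3: $\nu_1=\nu_3=0$.} Suppose that $W^+_\gamma\equiv0$. The antisymmetric matrix $T$ is an equivariant bilinear function of $q$ and $(\Lambda,W^-)$, so it vanishes. Then $Bk^q$ has order $\geqslant-1$, and it is regular by \eqref{bianchi}. So $G'(k^q)$ is regular and divergence-free. Adding a regular series to $k^q$, we obtain a solution of $G'(k)=0$.

The linearized selfdual Weyl curvature $\Psi$ of $k$ is insensitive to Lie derivatives. It satisfies $\delta\Psi=0$ and $\Psi_{-6}=0$. Its lowest term solves the flat equation, so it is harmonic. It cannot have order $-2$, since a nonzero constant Weyl tensor divided by $r^2$ is not divergence-free. It cannot have order $-4$ either, since the equation is conformally invariant and the inversion exchanges the orders $i$ and $-6-i$. Hence $\Psi$ has order $\geqslant0$, and $\Psi_0$ contains no logarithm. Lemma \ref{lem P}(2) gives $\PP=0$.

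Apply this to the Taub-NUT metric at its nut, oriented so that $W^+=0$. There $\Lambda=0$ and $\det W^-\neq0$, so $\nu_3=0$. Then apply it to $\overline{\mathbb{CP}}{}^2$. There $\PP^+=0$ by \eqref{formula}, so $\nu_1=0$.

\emph{Step 4: $\nu_2=0$.} Let $\gamma$ be the Kähler-Einstein metric of $\Sp^2\times\Sp^2$. Let $\varphi=r^{-2}+\cdots$ be a series with $\nabla^*\nabla\varphi=2\Lambda\varphi$, and let $k$ be the variation of $\gamma$ with Kähler potential $\varphi$. Then $G'(k)=0$. The term $k_{-4}$ is a nonzero multiple of $(\eh)_{-4}$, so $q$ is a nonzero multiple of $W^+(0)$.

The series $N\varphi$ is regular. Hence $Nk$ is a regular infinitesimal Kähler-Einstein deformation, and it does not change the eigenvalues of $W^+$. By Lemma \ref{lem P}(2), $\PP(q)=0$. Here $\PP^+(q)=0$ and $|W^-|^2\tr(q^2W^+)\neq0$, so $\nu_2=0$.
\end{proof}

\subsection{Contribution of the Eguchi-Hanson metric}

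Fix $j$ and drop it from the notation. Let $R$ be the matrix of $\Rp_\gamma(0)$. Rotate about the first axis, which preserves $\eh$, so that $R_{23}=0$. Set $a=R_{22}$ and $b=R_{33}$; these numbers now depend on $n$. The formula for $R_{11}$ below is a form of Biquard's second obstruction \cite{biq2}. We prove it because we need its constant.

\begin{prop}\label{prop bubble}
Assume that $t\geqslant\tau^2$. Then $R_{12}$ and $R_{13}$ are $O^*(\tau)$, and
$$R_{11}=\tfrac12\,t\,ab+O^*(\tau^2).$$
Moreover $k_{-4}=H(t^2q^0+t^3q^1)+\Lie_X\e+O^*(\tau^4)$, where $q^1$ is bounded and
$$q^1_{22}-q^1_{33}=-\tfrac13(a-b)+O^*(\tau).$$
\end{prop}

\begin{proof}
\emph{First order.} By Lemma \ref{lem small}, $d_\eh\Ric(h_1)-\Lambda\eh=O^*(\tau)$. This expression is linear on the finite-dimensional space $\mathcal V$. So $h_1=\hat h+O^*(\tau)$, where $\hat h\in\mathcal V$ solves the linearized Einstein equation exactly, for its own constant.

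Use the frame of $\Lambda^+$ obtained by projecting and orthonormalizing $(\omega^i)$. Let $\hat R$ and $\hat A$ be the variations of the curvature and of the connection in the direction $\hat h$. By \eqref{weitz}, the entries of $\hat R$ are bounded harmonic functions, hence constants. Their value at infinity gives $\hat R=R+O^*(\tau)$. By \eqref{structure}, $d\hat A^i=\sum_k\hat R_{ik}\omega^k$. Integrating over $\Sp^2$ gives $\hat R_{i1}=0$. It follows that the $\hat A^i$ are closed on $\Sp^2$, hence exact on $\Sp^2$.

\emph{The term of order $-4$.} The tensor $\hat h$ has no term of order $0$, and $\eh$ has only the orders $0,-4,-8,\dots$. So $\hat h_{-4}$ is a harmonic solution of the flat linearized equation. Its linearized $W^+$ is the term of order $-6$ of $\hat R$, which vanishes. Thus $\hat h_{-4}=H(q^1)+\Lie_X\e$, and Proposition \ref{prop family}(3) gives the form of $k_{-4}$.

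Average $\hat h$ over $SU(2)$ and over the isometries of $\eh$ which change the signs of two of the $\sigma_i$. Then take the part which is odd under the rotation exchanging the axes $2$ and $3$. This projection kills Lie derivatives, and its result has the form \eqref{odd}.

For $\eh$ we have $w_1=y/4$, $w=r^2/4$, $w_1'=w^2$, $w'=w_1w$ and $A_i=R_i=0$. So \eqref{lin} gives $\psi=\varepsilon w$, with $\varepsilon=\frac12(\hat R_{22}-\hat R_{33})$, and $(w\phi)'=\varepsilon w^4$. As $\phi/w$ is bounded at $y=1$,
$$\frac{\phi}{w}=\varepsilon\,\frac{y^3-3y+2}{12\,r^4}.$$
The part of order $-4$ of \eqref{odd} is then $-\frac\varepsilon3H(\diag(0,1,-1))$. This gives $q^1_{22}-q^1_{33}$.

\emph{Second order.} Keep the terms of degree $\leqslant2$ in the inner expansions. By Lemma \ref{lem small}, equations \eqref{structure} and \eqref{weitz} then hold up to $O^*(t\tau^2)$, with Einstein constant $t\Lambda$. The curvature is $t(\hat R+S)$ with $S=O^*(\tau)$, and the connection is $t\hat A+O^*(t\tau)$.

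Take the entry $(1,1)$ of \eqref{weitz}. On the left-hand side, the connection contributes $t^2$ times a commutator with $\hat R$. Its entry $(1,1)$ vanishes because $\hat R_{i1}=0$. On the right-hand side, the entry $(1,1)$ equals $4ab$ when $\Rp=\diag(0,a,b)$. Therefore
$$\Delta S_{11}=-4t\,ab+O^*(\tau^2).$$
Next, integrate the second equation of \eqref{structure} over $\Sp^2$. We have $\int_{\Sp^2}\hat A^2\wedge\hat A^3=0$ by exactness, and $\hat R_{1k}=0$. So the mean of $S_{11}$ on $\Sp^2$ is $O^*(\tau^2)$.

By \eqref{radial}, the $SU(2)$-average of $S_{11}$ is thus
$$-\tfrac12\,t\,ab\,(y-1)+O^*(\tau^2).$$
Since $y=r^2+O(r^{-2})$, its term of order $0$ is $\frac12t\,ab+O^*(\tau^2)$. By \eqref{degrees}, terms of order $0$ have equal inner and outer degrees. By Proposition \ref{prop family}(2), the term of order $0$ of $\hat R+S$ is therefore $R+O^*(\tau^2)$. This gives $R_{11}$.
\end{proof}

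\begin{prop}\label{prop value}
There is a universal constant $c_2\neq0$ such that, for every $j$,
$$\partial_{\ell_j}f=c_2\,t_j^5\,ab(a-b)^2+O^*(\tau^6).$$
\end{prop}

\begin{proof}
If $t_j<\tau^2$, then $k_{-4}=O^*(\tau^4)$. Both sides are $O^*(\tau^6)$, by Proposition \ref{prop local} and Lemma \ref{lem P}(3) with $q=0$.

Otherwise, the same results give $\partial_{\ell_j}f=\frac14\PP(q)+O^*(\tau^6)$, with $q=t^2q^0+t^3q^1$. The off-diagonal entries of $R$ and of $q/t^2$ are $O^*(\tau)$. Invariance under the diagonal matrices of $SO(3)$ shows that $\PP$ has no term of degree one in these entries. So they contribute $O^*(\tau^6)$, and we may use \eqref{formula}.

Both factors of \eqref{formula} are unchanged when a constant is added to the $q_i$. Modulo constants,
$$(q_1,q_2,q_3)=t^2\big(-1+O(t),\,\epsilon,\,-\epsilon\big),\qquad\epsilon=-\tfrac16t(a-b)+O^*(\tau^2).$$
The first factor is $t^2\big(-(a-b)+O^*(\tau)\big)$. The second is
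$$t^2\big(-R_{11}(a-b)+2\epsilon ab+O^*(\tau^2)\big)=-\big(\tfrac12+\tfrac13\big)t^3ab(a-b)+O^*(t^2\tau^2).$$
The result follows, with $c_2=\frac5{24}c_1$.
\end{proof}

\section{Obstructions to the desingularization}

Let $a_{n,j}$ and $b_{n,j}$ be the numbers $a$ and $b$ at $p_j$, and let $D_{n,j}=a_{n,j}b_{n,j}(a_{n,j}-b_{n,j})^2$. Propositions \ref{prop freeze} and \ref{prop value} give
\begin{equation}\label{rule}
\sum_jt_{n,j}^5(D_{n,j})_\pm\leqslant50\sum_jt_{n,j}^5(D_{n,j})_\mp+O^*(\tau_n^6).
\end{equation}

\subsection{The general case}

\begin{proof}[Proof of Theorem \ref{thm bal}]
For $j\in J$, Proposition \ref{prop bubble} shows that $D_{n,j}\to a_jb_j(a_j-b_j)^2$. Divide \eqref{rule} by $\tau_n^5$ and let $n\to\infty$. If one of these limits is nonzero, another one must have the opposite sign.
\end{proof}

\subsection{Ricci-flat orbifolds}

\begin{proof}[Proof of Theorem \ref{thm RF}]
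Let $p_{j_0}$ satisfy \eqref{scales}. Pass to a subsequence along which $t_{n,j_0}\geqslant\tau_n^\theta$ for some $\theta<6/5$. By \eqref{critical} and Proposition \ref{prop freeze}, $\Lambda_n=O(\tau_n^{19})$. For each $j$ with $t_{n,j}\geqslant\tau_n^2$, Proposition \ref{prop bubble} then gives $a_{n,j}+b_{n,j}=O^*(\tau_n)$, so that
$$D_{n,j}=-4a_{n,j}^4+O^*(\tau_n).$$
The other indices contribute $O(\tau_n^{10})$ to \eqref{rule}. Hence $t_{n,j_0}^5a_{n,j_0}^4=O^*(\tau_n^6)$, and $a_{n,j_0}\to0$. All the entries of $R$ then tend to $0$, that is, $\Rp_{\g_o}(p_{j_0})=0$.

Assume now that the $\g_n$ are stable and Ricci-flat, and fix any $j$. By \eqref{close} and elliptic regularity, $\g_n-\eh_{t_j}$ is bounded in $r_D^{3/2}C^3$ near the bubble. In the frame used in Proposition \ref{prop bubble}, the connection $A$ and the matrix $R^n$ of $\Rp_{\g_n}$ satisfy
$$|A|\leqslant Cr_D^{1/2},\qquad|\nabla A|+|R^n|+r_D|dR^n|\leqslant Cr_D^{-1/2}.$$
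So \eqref{weitz} gives $|\Delta R^n_{ik}|\leqslant Cr_D^{-1}$. By \eqref{radial}, $\Delta r_D\geqslant2r_D^{-1}$ on $\{r\leqslant\delta\}$, for small $\delta$ and large $n$. The maximum principle and the smooth convergence on $\{r=\delta\}$ yield
$$\limsup_{n\to\infty}\ \sup_{r\leqslant\delta}\big|R^n-\Rp_{\g_o}(p_j)\big|\leqslant C\delta .$$

Identify traceless symmetric $2$-tensors with $\Lambda^+$-valued anti-selfdual $2$-forms. On a Ricci-flat $4$-manifold, the Weitzenböck formula reads (compare \cite{biq2,biq3})
$$\langle Ph,h\rangle_{L^2}=\|d_Ah\|_{L^2}^2-\int\langle W^+h,h\rangle\,dv .$$
Let $\omega$ be the closed anti-selfdual form of $\eh_{t_j}$ with unit $L^2$-norm. It satisfies $|\omega|\leqslant Ct_jr_D^{-4}$. For a unit vector $\zeta\in\RR^3$, take $h=(\chi(2r/\delta)\omega)^-\otimes\sum_i\zeta_i\Sigma^i$, where the anti-selfdual part is taken for $\g_n$. Then
$$\|d_Ah\|_{L^2}^2\leqslant C\int_{r\leqslant\delta}t_j^2r_D^{-7}\,dv+C_\delta t_j^2\longrightarrow0,$$
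while $\|h\|_{L^2}$ has a positive limit. Stability gives $\langle\Rp_{\g_o}(p_j)\zeta,\zeta\rangle\leqslant C\delta$ for all small $\delta$. So $\Rp_{\g_o}(p_j)$ is nonpositive and traceless, hence zero.
\end{proof}

\subsection{Orbifolds with one singular point}

\begin{proof}[Proof of Theorem \ref{thm one}]
By Theorem \ref{thm bal}, $a_1b_1(a_1-b_1)^2=0$. As $a_1+b_1=\Lambda_o$, this gives the two alternatives.

Assume that $\g_o$ has integrable Einstein deformations. Here $t=\tau$, and we write $f=f_0+tf_1+t^2f_2+t^3f_3+O^*(t^4)$, where $f_0$ is the value of the functional at $g_x$. Integrability says that, in a slice, the functional $\int(\Scal-2\Lambda_o)\,dv$ is Morse-Bott at $\g_o$. Near $\g_o$, it therefore differs from its critical value by at most a constant times the square of the $C^\alpha$-norm of its gradient. We have $G(g_x)=O^*(t^2)$ and $\Lambda_n-\Lambda_o=O(t^{19})$. Hence $f_0=4\Lambda_o+O^*(t^4)$.

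The expansion of $(t\partial_t+\partial_\ell)f$ is the finite part of $-\int\langle G,t\partial_tg\rangle\,dv$. By Proposition \ref{prop family}, it has no term of degree $1$, so $f_1=0$. In degree $2$, the outer contribution is linear in $G(g_x)$, and the inner one is the finite part of
$$-\int_{T^*\Sp^2}\big\langle d_\eh\Ric(h_1)-\Lambda\eh,\ \mathbf o\big\rangle\,dv .$$
When $H_2$ solves the linearized Einstein equation, this integral is Biquard's first obstruction. It is a fixed nonzero multiple of the entry $(1,1)$ of the selfdual curvature of $H_2$, see \cite{biq1} and \cite[Section 2.1]{ozu3}. Here $H_2$ is within $O^*(t^2)$ of such a solution. So, for some $c\neq0$, the polynomial $2f_2+\partial_\ell f_2-2cR_{11}$ in $\ell$ has coefficients $O^*(t^2)$. It follows that
$$f_2=cR_{11}+O^*(t^2).$$

Proposition \ref{prop freeze} and the estimate on $f_0$ give $t^2f_2+t^3f_3=O^*(t^4)$. Proposition \ref{prop value} gives $\partial_\ell f=O^*(t^5)$, so \eqref{critical} yields $2t^2f_2+3t^3f_3=O^*(t^4)$. Hence $f_2=O^*(t^2)$, and $R_{11}=O^*(t^2)$. By Proposition \ref{prop bubble}, $a_{n,1}b_{n,1}=O^*(t)$, and so $a_1b_1=0$.
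\end{proof}

\appendix

\section{Function spaces}\label{app}

Fix $0<\alpha<1$. For a positive weight $\mu$ on $M$, the norm of a tensor $s$ in $\mu C^{k,\alpha}$ is
$$\sup_M\ \mu^{-1}\Big(\sum_{i\leqslant k}r_D^i|\nabla^is|+r_D^{k+\alpha}[\nabla^ks]_\alpha\Big).$$
It is computed with $g^D_t$, and the Hölder seminorm is taken on balls of radius a small multiple of $r_D$. We write $C^{k,\alpha}$ when $\mu=1$. On $M_o$ we replace $r_D$ by $r$, extended by a positive function away from the singular points. On $T^*\Sp^2$ we replace it by $\rho$.

We use the standard theory of Laplace type operators on conical ends \cite{lm}. For $\ZZ_2$-invariant sections, the critical exponents are the even integers for $2$-tensors, and the odd integers other than $-1$ for vector fields. For the other exponents the operators are Fredholm. If the source has an expansion as a series, so does the solution.

Let $\mathcal D_t$ be the linearization at the identity of the map which sends $\psi:(M,g^D_t)\to(M,\bar g_t)$ to its tension field plus $V_o\circ\psi$. Let $\mathcal D_0$ be the same operator on $M_o$.

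\begin{lem}\label{lem right}
There is a finite-dimensional space $\Xi$ of vector fields supported away from the singular points such that, for small $t$, the operator
$$r_D\varpi^\beta C^{3,\alpha}\oplus\Xi\longrightarrow r_D^{-1}\varpi^\beta C^{1,\alpha},\qquad(X,\xi)\longmapsto\mathcal D_tX+\xi,$$
has a right inverse bounded independently of $t$.
\end{lem}

\begin{proof}
The operator $\mathcal D_0$ is Fredholm on $r^{1+\beta}C^{3,\alpha}(M_o)$. Its cokernel is represented by distributions on $M_o\setminus\{p_j\}_j$. So its range has a complement $\Xi$ supported away from the singular points. On $\eh$, the operator $\nabla^*\nabla$ on vector fields is injective on decaying fields by the maximum principle. As there is no critical exponent in $(-3,1)$, it is an isomorphism from $\rho^{1-\beta}C^{3,\alpha}$ to $\rho^{-1-\beta}C^{1,\alpha}$.

Split a source term near $r=t_j^{1/4}$, and solve for each piece on its model space. Cut off the orbifold solution at $r\sim t_j^{3/8}$, and the bubble solution at $r\sim t_j^{1/8}$. The cut-off errors have relative size $O(t_j^{\beta/4})$. On the supports, $\mathcal D_t$ differs from the model operators by $o(1)$. A Neumann series gives the right inverse.
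\end{proof}

\begin{lem}\label{lem est}
Let $L_t$ be the linearization of $\mathcal E$ at $g^D_t$, for $\Lambda=\Lambda_o$ and $\xi=0$. For small $t$, every $2$-tensor $h$ and every $w\in W_t$,
$$\|h\|_{r_D^{3/2}C^{2,\alpha}}\leqslant C\Big(\|L_th-w\|_{r_D^{-1/2}C^\alpha}+|\Pi_oh|+\sum_jt_j^{-3/4}|\Pi_jh|\Big).$$
\end{lem}

\begin{proof}
Otherwise there is a sequence with $t\to0$, with $\|h\|+\|w\|=1$ in these norms, and with right-hand side tending to $0$. On $M_o$, any limit satisfies $L_oh=w\in W_o$ and $\Pi_oh=0$, so it vanishes. On each bubble, any rescaled limit satisfies $P_\eh h=w\in W_b$ and $\Pi h=0$, so it vanishes too. Thus $\|w\|\to0$.

By the Schauder estimates, $r_D^{-3/2}|h|$ is then bounded below at points which lie in a neck and escape from both of its ends. Rescaling at these points gives a nonzero harmonic tensor on $(\RR^4\setminus\{0\})/\ZZ_2$ bounded by $r^{3/2}$. This is impossible, since $3/2$ is not a critical exponent.
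\end{proof}

\end{document}
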